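\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Nrat}{Nrat}
\DeclareMathOperator{\dv}{div}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hQ}{\widehat{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Rational curves through general points]{Spaces of rational curves through general points of low degree complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
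Let $X\subseteq\PP^n_{\C}$ be any smooth complete intersection of type $(d_1,\ldots,d_c)$ with $n\geq 2\sum d_j-c-1$. For every $e\geq2$, we show that the space of rational curves of degree $e$ through two general points of $X$ is compactified by an explicit complete intersection in a toric orbifold. The bound on $n$ is optimal, and the case $e=2$ contains a theorem of Pan on conics. If $n+1\geq\sum(d_j^2+d_j-1)$, the compactification is Fano with canonical singularities. For general $X$, this holds in the optimal range $n\geq\sum d_j^2$. The proofs use a degeneration to chains of lines, an estimate for families of non-free lines, and the connectedness theorem of Koll\'ar and Shokurov.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\C$. For a smooth projective variety $X\subseteq\PP^n=\PP(V)$ and an integer $e\geq2$, the Kontsevich space of two-pointed stable maps of genus $0$ and degree $e$ carries the evaluation morphism
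\[
\mathrm{ev}:\M_{0,2}(X,e)\rightarrow X\times X .
\]
We write $\F_e$ for its fiber over $(p,q)$, and $\F_e^\circ\subseteq\F_e$ for the open substack of maps with smooth domain.

\medskip\noindent
\textbf{Conditions.} Unless we say otherwise,
\begin{itemize}
\item $X$ is a smooth complete intersection defined by forms $F_1,\ldots,F_c$ of degrees $2\leq d_1\leq\cdots\leq d_c$, and we put
\[s=\textstyle\sum_j d_j,\qquad N=\dim X=n-c,\qquad \iota=n+1-s;\]
\item $N\geq2$ and $n\geq 2s-c-1$, that is, $2\iota>N$ (so $\iota\geq2$);
\item $(p,q)$ lies in a suitable dense open subset of $X\times X$, which may depend on $e$.
\end{itemize}

The spaces $\F_e$ are the based path spaces in the theory of rational simple connectedness of de Jong and Starr \cite{DS}, which involves curves of all degrees. For conics there is an exact description. Pan \cite[Theorem 1.1]{Pan} proved that if $n\geq2s-c+1$, then sending a conic to its plane embeds $\F_2$ in $\PP^{n-2}=\PP^n/\Span(p,q)$ as a smooth complete intersection. Its type is obtained from
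\begin{equation}\label{pantype}
(1,1,2,2,\ldots,d_j-1,d_j-1,d_j)_{1\leq j\leq c}
\end{equation}
by deleting $(1,1,2)$. For $n=2s-c-1$ the conics were counted by Beauville \cite{Bea} and by Bonavero and H\"oring \cite{BH}.

We extend Pan's theorem to every degree. The ambient space is defined as follows. Let $\Gamma=\Gm^{e-1}$, with basis of characters $H_1,\ldots,H_{e-1}$, and put $H_0=H_e=0$. Let $\Gamma$ act on tuples $(x_k,u_k)_{0<k<e}$, where $x_k\in V$ and $u_k\in\C$, with weights
\begin{equation}\label{grading}
\deg x_k=H_k,\qquad \deg u_k=2H_k-H_{k-1}-H_{k+1}.
\end{equation}
Let $U$ be the open set where $(x_k,u_k)\neq(0,0)$ for every $k$, and let $T_e=[U/\Gamma]$. This is a projective toric orbifold, and $T_2$ is the weighted projective space $\PP(1^{n+1},2)$. A map in $\F_e^\circ$ has a parametrization $p+x_1t+\cdots+x_{e-1}t^{e-1}+qt^e$. Sending it to $(x_k,1)_k$ defines an immersion
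\[\varphi:\F_e^\circ\rightarrow T_e.\]
By a complete intersection in $T_e$ we mean the zero locus of a regular sequence of $\Gamma$-homogeneous polynomials. Its type is the list of their degrees. Local properties of a substack of $T_e$ are those of its preimage in $U$.

Our main theorem is as follows.

\begin{theorem}\label{main}
Under the conditions above, $\F_e^\circ$ is nonempty for every $e\geq2$. The closure $\Q_e$ of $\varphi(\F_e^\circ)$ is a complete intersection in $T_e$ of dimension $e\iota-N-1$ and of type
\begin{equation}\label{type}
\bigl((d_j-r)H_k+rH_{k+1}\bigr),
\end{equation}
where $1\leq j\leq c$, $0\leq k<e$, $0\leq r<d_j$ and $(k,r)\neq(0,0)$. Moreover:
\begin{enumerate}
\item $-K_{\Q_e}=\bigl(n+1-\sum_jd_j^2\bigr)(H_1+\cdots+H_{e-1})+H_1+H_{e-1}$.
\item $\Q_e$ is connected if its dimension is positive, and it is normal if $\iota\geq3$.
\item $\Q_2\cong\F_2$, and the conclusion of Pan's theorem holds for $n\geq2s-c-1$.
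\end{enumerate}
\end{theorem}

The range cannot be enlarged. If $n<2s-c-1$, then $\F_2$ is empty by a dimension count. Moreover, for each Fano multidegree with $n<2s-c-1$ there is a smooth $X$ for which our equations have a zero locus of excess dimension in all large degrees (Proposition \ref{sharp}).

For $e\geq3$ the compactification $\Q_e$ differs from $\F_e$ and need not be smooth. The following result takes the place of smoothness.

\begin{theorem}\label{fano}
Assume that
\begin{enumerate}
\item[(a)] $n+1\geq\sum_j(d_j^2+d_j-1)$ and $X$ is any smooth complete intersection, or
\item[(b)] $n\geq\sum_jd_j^2$ and $X$ is general (for the given $e$).
\end{enumerate}
Then $\Q_e$ is irreducible, it has Gorenstein canonical singularities, and $-K_{\Q_e}$ is ample. The scheme $\Mor_e(\PP^1,X)$ of morphisms of degree $e$ has canonical singularities as well.
\end{theorem}

If $n<\sum d_j^2$ and $e\geq5$, then $-K_{\Q_e}$ is not ample. If $n+1<\sum d_j^2$ and $e$ is large, then the singularities of $\Q_e$ are not canonical (Proposition \ref{sharp}). So (b) is optimal, and (a) is optimal up to $s-c-1$. We have not been able to decide whether the bound in (b) suffices for every smooth $X$.

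Glas and Hase-Liu \cite{GH} proved that spaces of rational curves on an arbitrary smooth hypersurface of degree $d$ have canonical, and even terminal, singularities when $n$ is exponentially large in $d$. Starr \cite{St} obtained canonical singularities for general hypersurfaces with $n\geq d+e$. The bound in (a) is quadratic in the degrees and does not involve $e$.

We also treat any number of points, when their preimages in $\PP^1$ are prescribed. Here the ambient space is an ordinary projective space.

\begin{theorem}\label{mpoints}
Let $e\geq m\geq1$ with $e\iota\geq(m-1)N$. Fix distinct points $t_1,\ldots,t_m\in\PP^1$, and let $p_1,\ldots,p_m\in X$ be general. The scheme of morphisms $f:\PP^1\rightarrow X$ of degree $e$ with $f(t_k)=p_k$ for all $k$ is open and dense in a reduced complete intersection in $\PP^{(n+1)(e+1-m)+m-1}$ of dimension $e\iota-(m-1)N$. For each $j$, its type contains $m$ copies of $(1,2,\ldots,d_j-1)$ and $d_j(e-m)+1$ copies of $d_j$, and there are no other entries.
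\end{theorem}

For $e=m\geq3$ and general $t_k$, this type was found by Pan \cite{Pan2}, who also proved smoothness under further hypotheses. When $e\iota=(m-1)N$, B\'ezout's theorem shows that there are exactly
\[\prod_{j=1}^c\bigl((d_j-1)!\bigr)^m\,d_j^{\,d_j(e-m)+1}\]
such morphisms. The corresponding virtual count is due to Buch and Pandharipande \cite{BP}. Its enumerativity for hypersurfaces of lower degree is studied in \cite{LP} and \cite{Li}, and contact conditions at the points $t_k$ already appear in \cite{Li}.

Several ingredients come from earlier work. The orbifold $T_e$ is a fiber of Jinzenji's toric space of two-pointed quasimaps to $\PP^n$ (\cite{Jin}, \cite{Sai}, see also \cite{CK}), and the classes (\ref{type}) occur in his Euler class formulas. The point of Theorem \ref{main} is that these classes are realized by a regular sequence, with no extra components, for every smooth $X$ in the range. The leading term argument in Lemma \ref{key} is adapted from Beheshti and Riedl \cite{BR}. Lemma \ref{center} is a relative form of a bound of de Fernex, Ein and Musta\c t\u a \cite{dFEM}.

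The theorems are proved in Section 6. In Section 3 we write down the equations of $\Q_e$. They degenerate to the equations of chains of $e$ lines on $X$. In Section 4 we bound families of non-free lines and deduce that the space of chains has the expected dimension. In Section 5 we show that the locus of non-rational singularities of a complete intersection of low degree is empty or large. For the space of chains, a large locus would violate the bound of Section 4.

We use the following notation.
\begin{itemize}
\item $\hX\subseteq V$ is the affine cone over $X$. A point of $X$ and a chosen vector over it have the same name.
\item For a form $F$, we write $F(x+ty)=\sum_rF^{(r)}(x,y)t^r$. The differential of $F$ at $x$ is $dF(x)\in V^\vee$.
\item $\Nrat(Y)$ is the closed set of points at which a scheme $Y$ fails to be normal with rational singularities.
\end{itemize}

\section{Preliminaries}

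A morphism $f:\PP^1\rightarrow X$ is free if $f^*T_X$ is globally generated.

\begin{lemm}[{\cite[II.3.5.4, II.3.10]{Ko}}]\label{free}
Fix $e$. There is a dense open set $X^\circ\subseteq X$ such that every morphism $\PP^1\rightarrow X$ of degree at most $e$ which meets $X^\circ$ is free. At a free morphism, $\Mor_e(\PP^1,X)$ is smooth of dimension $N+e\iota$, and evaluation at any given point of $\PP^1$ is a smooth map to $X$.
\end{lemm}

Let $Y_1\subseteq V\times V$ be the scheme defined by all the $F_j^{(r)}(x,y)$. Its points are the pairs whose span lies in $\hX$. Let $P=\bigoplus_j\C[t]_{\leq d_j-1}$, a space of dimension $s$, and define
\[J_{x,y}:V\rightarrow P,\qquad w\mapsto\bigl(dF_j(x+ty)(w)\bigr)_j.\]

\begin{lemm}\label{lines}
Suppose that $(x,y)\in Y_1$ spans a line $\ell$.
\begin{enumerate}
\item If $(w,0)$ or $(0,w)$ is tangent to $Y_1$ at $(x,y)$, then $w\in\ker J_{x,y}$.
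\item $J_{x,y}$ is surjective if and only if $\ell$ is free. In that case the second projection $Y_1\rightarrow\hX$ is smooth of relative dimension $\iota$ at $(x,y)$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), differentiate $F_j(x+ty)=0$. The map $J_{x,y}$ is induced by the surjection $V\otimes\OO_\ell\rightarrow\bigoplus\OO_\ell(d_j-1)$, whose kernel is an extension of $T_X|_\ell(-1)$ by $\OO_\ell(-1)$. So its cokernel is $H^1(\ell,T_X|_\ell(-1))$. Finally, $Y_1$ is defined in $V\times\hX$ by the $s$ equations $F_j^{(r)}$ with $r<d_j$, and their Jacobian with respect to $x$ is $J_{x,y}$.
\end{proof}

We need some standard facts on rational singularities. The locus $\Nrat$ is compatible with pullback by smooth morphisms. A Gorenstein singularity is rational if and only if it is canonical \cite[Corollary 5.24]{KM}. If $Y$ has rational singularities, then so does a general fiber of any morphism from $Y$, by generic smoothness and generic base change applied to a resolution.

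\begin{lemm}[Elkik \cite{El}]\label{elkik}
Let $Y\rightarrow S$ be flat, with $S$ smooth. If the fiber through $y\in Y$ has rational singularities at $y$, then $Y$ and all its fibers have rational singularities in a neighborhood of $y$.
\end{lemm}

In particular, consider a family of affine cones, each given by $r$ homogeneous equations. The condition ``codimension $r$ with rational singularities'' is open on the base, because it can be tested at the vertex.

\section{An Embedding Map and Toric Geometry}

In this section no inequality on $n$ is needed, and $p,q\in X$ are arbitrary.

\begin{lemm}\label{toric}
The stack $T_e$ is a smooth proper Deligne--Mumford stack of dimension $(n+1)(e-1)$, and $-K_{T_e}=(n+1)\sum H_k+H_1+H_{e-1}$. A class $\theta=\sum\theta_kH_k$ with all $\theta_k>0$ is ample.
\end{lemm}

\begin{proof}
The substitution $H_k\mapsto k(e-k)$ gives every variable a positive weight. Hence the GIT quotient for $\theta$ is projective, and it suffices to show that the semistable and stable loci both equal $U$. If $x_k=u_k=0$, then the degree of every nonzero coordinate has $H_k$-coefficient at most $0$, so the point is unstable.

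At a point of $U$, let $S=\{k:u_k\neq0\}$. Put $b_k=0$ for $k\notin S$, and solve $2b_k-b_{k-1}-b_{k+1}=\theta_k$ for $k\in S$. The solution is unique, and it is positive on $S$ by concavity. Then
\[\theta=\sum_{k\in S}b_k\deg u_k+\sum_{k\notin S}(\theta_k+b_{k-1}+b_{k+1})\deg x_k .\]
This is a positive combination of $e-1$ independent degrees of nonzero coordinates, so the point is stable. The class $-K_{T_e}$ is the sum of the degrees of all variables.
\end{proof}

To write the equations we first let the end points vary. Take variables $x_0,\ldots,x_e\in V$ and $u_1,\ldots,u_{e-1}$, graded by (\ref{grading}) with $H_0,\ldots,H_e$ regarded as independent. Let $\widetilde F_j$ be the symmetric multilinear form of $F_j$, and write $d=d_j$ and $a_+=\max(a,0)$. For $0\leq\nu\leq de$, define
\begin{equation}\label{G}
G_{j,\nu}=\sum_{k_1+\cdots+k_d=\nu}\widetilde F_j(x_{k_1},\ldots,x_{k_d})\prod_{l=1}^{e-1}u_l^{\,\sum_i(k_i-l)_+-(\nu-dl)_+}.
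\end{equation}
The exponent of $u_l$ is the minimum of $\sum_i(k_i-l)_+$ and $\sum_i(l-k_i)_+$. It is nonnegative, and it vanishes exactly when all $k_i\leq l$ or all $k_i\geq l$.

Let $\cA_e\subseteq V^{e+1}\times\A^{e-1}$ be the scheme defined by these $es+c$ polynomials. Let $A_e$ and $Y_e$ be its fibers over $u=(1,\ldots,1)$ and $u=0$. We put $A_0=Y_0=\hX$.

\begin{lemm}\label{equations}
\begin{enumerate}
\item For $0\leq k<e$ and $0\leq r\leq d_j$, the polynomial $G_{j,d_jk+r}$ is homogeneous of degree $(d_j-r)H_k+rH_{k+1}$.
\item $A_e$ is the scheme of polynomials $f=\sum x_kt^k$ with $F_j(f)=0$ for all $j$.
\item The subscheme $u_l=0$ of $\cA_e$ is $\cA_l\times_{\hX}\cA_{e-l}$, the product being taken over $x_l$. In particular, $Y_e$ is the scheme of chains $(x_0,\ldots,x_e)$ with $(x_{k-1},x_k)\in Y_1$ for all $k$.
\end{enumerate}
\end{lemm}

\begin{proof}
By induction on $k$ we have $H_k+\sum_l(k-l)_+\deg u_l=H_0+k(H_1-H_0)$. So the degree of a term of (\ref{G}) depends only on $\nu$. The term with $d_j-r$ indices equal to $k$ and $r$ indices equal to $k+1$ involves no $u_l$, which gives (1). For $u=(1,\ldots,1)$, the polynomial $G_{j,\nu}$ is the coefficient of $t^\nu$ in $F_j(f)$. For $u_l=0$, the $G_{j,\nu}$ with $\nu\leq d_jl$ become the equations of $\cA_l$ in $x_0,\ldots,x_l$, and those with $\nu\geq d_jl$ become the equations of $\cA_{e-l}$ in $x_l,\ldots,x_e$.
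\end{proof}

Now set $x_0=p$, $x_e=q$ and $H_0=H_e=0$. This defines fibers $\hQ_e\subseteq\cA_e$, $A_e(p,q)\subseteq A_e$ and $Y_e(p,q)\subseteq Y_e$. The scheme $\hQ_e$ is cut out by the $es-c$ polynomials $G_{j,\nu}$ with $0<\nu<d_je$, whose degrees are (\ref{type}). From now on we define
\[\Q_e=[(\hQ_e\cap U)/\Gamma]\subseteq T_e .\]
In Section 6 we show that this is the closure in Theorem \ref{main}.

The torus $\Gamma$ acts on $(u_1,\ldots,u_{e-1})$ through an isogeny with kernel $\{(\zeta^k)_k:\zeta^e=1\}$. Hence its orbits on $\A^{e-1}$ are the coordinate strata, and the part of $\Q_e$ where all $u_k\neq0$ is $[A_e(p,q)/\mu_e]$. On the other hand, $\F_e^\circ$ is the quotient, by the rescaling of $t$, of the scheme of nowhere vanishing polynomials $p+x_1t+\cdots+\lambda qt^e\in A_e$ with $\lambda\neq0$. Normalizing $\lambda=1$ identifies $\F_e^\circ$ with the open substack of nowhere vanishing polynomials in $[A_e(p,q)/\mu_e]$. This is the immersion $\varphi$.

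\begin{lemm}\label{connected}
If $e\iota\geq N+1$, then $\Q_e$ is nonempty. If moreover $\dim\Q_e=e\iota-N-1>0$, then $\Q_e$ is connected.
\end{lemm}

\begin{proof}
Let $L=\sum L_kH_k$ be nonzero with all $L_k\geq0$. We claim that $H^i(T_e,\OO(-L))=0$ for $i<\dim T_e$.

By the K\"unneth formula, $H^i(U,\OO)$ has a basis of Laurent monomials. For each of them there is a set $S\subseteq\{1,\ldots,e-1\}$ with $i=(n+1)|S|$ such that the exponents of the variables $(x_k,u_k)$ are all negative for $k\in S$ and all nonnegative for $k\notin S$. Take such a monomial of degree $-L$. Let $a_k$ be its total degree in $x_k$, let $b_k$ be the exponent of $u_k$, and put $b_0=b_e=0$. Then
\[a_k+2b_k-b_{k-1}-b_{k+1}=-L_k.\]
If $i<\dim T_e$, choose a maximal interval $[k_1,k_2]$ in the complement of $S$. On $[k_1-1,k_2+1]$ the sequence $b_k$ is convex, nonpositive at the ends and nonnegative inside. So it vanishes there, and neither end lies in $S$. Thus $S$ is empty and $a_k=-L_k$ for all $k$, which forces $L=0$. This proves the claim.

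Let $K_\bullet$ be the Koszul complex on $T_e$ of our $R=es-c$ equations. Note that $\dim T_e-R=e\iota-N-1$. If $\Q_e$ is empty or has codimension $R$, then $K_\bullet$ resolves $\OO_{\Q_e}$. The claim gives $H^{i-1}(K_i)=0$ for $1\leq i\leq R$, so $\C\rightarrow H^0(\OO_{\Q_e})$ is injective. If $R<\dim T_e$, it also gives $H^i(K_i)=0$ for these $i$, so the map is surjective.
\end{proof}

\section{The Geometry of Chains of Lines}

For an irreducible closed subset $Z\subseteq Y_1$, let $a(Z)$ be the dimension of a general nonempty fiber of $(x,y)\mapsto y$ on $Z$. Let $b(Z)$ be the same number for $(x,y)\mapsto x$. By generic smoothness, $a(Z)$ and $b(Z)$ are the dimensions of
\[W_1=\{w:(w,0)\in TZ\}\quad\text{and}\quad W_2=\{w:(0,w)\in TZ\}\]
at a general point of $Z$. We call $Z$ a bicone if it is stable under scaling $x$ and $y$ separately.

\begin{lemm}\label{key}
Let $Z\subseteq Y_1$ be an irreducible bicone whose general point spans a non-free line.
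\begin{enumerate}
\item We have $a(Z)+b(Z)\leq N+2$.
\item If $Z$ is stable under all the maps $(x,y)\mapsto(x+\tau y,y)$, then $b(Z)\leq s-c$.
\end{enumerate}
In either statement, equality implies $a(Z)=b(Z)$.
\end{lemm}

\begin{proof}
Call $\alpha=(\alpha_j)\in P^\vee$ a relation at $(x,y)$ if $\alpha\circ J_{x,y}=0$. At a general point of $Z$, let $\rho<s$ be the rank of $J_{x,y}$, and let $h$ be the largest index such that some relation has $\alpha_h\neq0$. For $z\in\hX$, let $R_z$ be the constructible set of vectors $y$ such that $z,y$ span a line on $X$ and
\begin{itemize}
\item $J_{z,y}$ has rank $\rho$,
\item every relation at $(z,y)$ has $\alpha_j=0$ for $j>h$,
\item some relation at $(z,y)$ has $\alpha_h(t^{d_h-1})\neq0$.
\end{itemize}
Replacing $y$ by $\beta y+\gamma z$, with $\beta\neq0$, changes $J_{z,y}$ by an automorphism of each summand of $P$ which rescales $t^{d_j-1}$. So these substitutions preserve $R_z$.

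We claim that
\begin{equation}\label{Rz}
\dim R_z\leq\rho-c+1.
\end{equation}
Consider the pairs $(y,\alpha)$, where $y\in R_z$ and $\alpha$ is a relation at $(z,y)$ with $\alpha_h(t^{d_h-1})=1$. They form a set of dimension $\dim R_z+s-\rho-1$. Map it to $\C^{s-c}$ by the values $\alpha_j(t^r)$ with $r\leq d_j-2$. It suffices to show that the fibers are finite.

Fix these values and put $\beta_j=\alpha_j(t^{d_j-1})$. The coefficient of $t^r$ in $dF_j(z+ty)$ has degree $r$ in $y$, and for $r=d_j-1$ it equals $dF_j(y)$. Since $\alpha_j=0$ for $j>h$, the equation $\alpha\circ J_{z,y}=0$ gives
\[\Bigl\|\sum_j\beta_j\,dF_j(y)\Bigr\|\leq C(1+\|y\|)^{d_h-2}\]
for a constant $C$. Because $X$ is smooth, the $dF_j$ are linearly independent on the unit sphere of $\hX$. By compactness and $\beta_h=1$, the left side is at least $C'\|y\|^{d_h-1}$ for some $C'>0$. So $y$ ranges over a bounded constructible subset of $V$, which is finite. The $\beta_j$ are then determined by $y$, again by independence. This proves (\ref{Rz}).

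A relation $\alpha$ at $(x,y)$ gives a relation at $(x+\tau y,y)$ by translating $t$. The value of its $h$-th component on $t^{d_h-1}$ is $\alpha_h((t-\tau)^{d_h-1})$, which is a nonzero polynomial in $\tau$ if $\alpha_h\neq0$. Hence we can fix $\tau\neq0$ such that $y\in R_{x+\tau y}$ for general $(x,y)\in Z$. Put $Z_\tau=\{(x+\tau y,y):(x,y)\in Z\}$. By (\ref{Rz}),
\begin{equation}\label{btau}
b(Z_\tau)\leq\rho-c+1.
\end{equation}

Suppose that equality holds in (\ref{btau}). Then a general fiber of the first projection of $Z_\tau$ is a union of components of the closure of $R_z$. So $Z_\tau$ is stable under $(z,y)\mapsto(z,y+\gamma z)$. It follows that the Lie algebra of the stabilizer of $Z$ in $\mathrm{GL}_2$ contains $\left(\begin{smallmatrix}-\tau&-\tau^2\\1&\tau\end{smallmatrix}\right)$ as well as the diagonal matrices. These generate $\mathfrak{gl}_2$. Thus $Z$ is stable under exchanging $x$ and $y$, and $a(Z)=b(Z)$.

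In case (2) we have $Z_\tau=Z$, and (\ref{btau}) gives the assertion because $\rho\leq s-1$. For (1), Lemma \ref{lines} gives $\dim(W_1+W_2)\leq n+1-\rho$. If $w\in W_1\cap W_2$, then $(-\tau w,w)$ is tangent to $Z$, so $(0,w)$ is tangent to $Z_\tau$. Therefore
\[a(Z)+b(Z)\leq(n+1-\rho)+b(Z_\tau)\leq N+2.\]
In both cases, equality forces equality in (\ref{btau}).
\end{proof}

\begin{prop}\label{chains}
For every $e\geq0$, the scheme $Y_e$ is a complete intersection in $V^{e+1}$ of dimension $N+1+e\iota$.
\end{prop}

\begin{proof}
We first check that $a(Z)+b(Z)\leq2\iota$ for every irreducible bicone $Z\subseteq Y_1$. Let $(x,y)$ be its general point.
\begin{itemize}
\item If $x=0$ or $y=0$, the sum is at most $N+1\leq2\iota$.
\item If $x$ and $y$ are nonzero and proportional, the sum is $2$.
\item If they span a free line, each term is at most $\iota$ by Lemma \ref{lines}.
\item If they span a non-free line, Lemma \ref{key} shows that the sum is at most $N+2\leq2\iota+1$, and that it is even if it equals $N+2$. So it is at most $2\iota$.
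\end{itemize}

Let $\Sigma$ be a component of $Y_e$, and let $Z_k$ be the closure of its image under $(x_{k-1},x_k)$. Each $Z_k$ is a bicone. Choosing the vectors of a general chain in $\Sigma$ from left to right, or from right to left, we get
\[\dim\Sigma\leq N+1+\sum_kb(Z_k),\qquad\dim\Sigma\leq N+1+\sum_ka(Z_k).\]
The average of these bounds is at most $N+1+e\iota=(e+1)(n+1)-(es+c)$, and $Y_e$ is defined by $es+c$ equations.
\end{proof}

\begin{prop}\label{flat}
The map $\cA_e\rightarrow\A^{e-1}$ is flat, with fibers of pure dimension $N+1+e\iota$. The equations of $\hQ_e$ form a regular sequence, and $\hQ_e\rightarrow\A^{e-1}$ is flat, with fibers of pure dimension $e\iota-N-1$.
\end{prop}

\begin{proof}
The substitution $H_k\mapsto k(e-k)+1$ gives all the variables of $\cA_e$ positive weights. By Proposition \ref{chains}, the $G_{j,\nu}$ and the $u_l$ together form a homogeneous regular sequence. Hence $\OO(\cA_e)$ is a complete intersection ring which is free over $\C[u_1,\ldots,u_{e-1}]$.

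Since $(p,q)$ is general, $\dim Y_e(p,q)\leq\dim Y_e-2(N+1)=e\iota-N-1$. So the same argument applies to $\hQ_e$, with the weights $H_k\mapsto k(e-k)$.
\end{proof}

\begin{prop}\label{basepoints}
Let $M$ be either $A_e$ or the open subset $x_l\neq0$ of $A_l\times_{\hX}A_{e-l}$, where $0<l<e$. Let $M(p,q)$ be its fiber over $(p,q)$. The locus in $M(p,q)$ where the polynomial, or one of the two polynomials, has a zero in $\C$ has codimension at least $\iota-1$. Its complement is smooth.
\end{prop}

\begin{proof}
A polynomial vanishing at $t=a$ can be divided by $t-a$, which keeps its leading coefficient. For the second factor of the product we have $a\neq0$, and we divide by $1-t/a$ instead, which keeps the constant coefficient. The result is a point of a fiber of $\cA_{e-1}\rightarrow\A^{e-2}$. By Proposition \ref{flat}, the locus of such points in $M$ has dimension at most $1+N+1+(e-1)\iota=\dim M-(\iota-1)$. Passing to a general fiber over $\hX\times\hX$ gives the first assertion.

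At any other point of $M(p,q)$, each polynomial defines a morphism through $p$ or $q$, which is free. Over free morphisms, $A_k$ is a $\Gm$-torsor over $\Mor_k(\PP^1,X)$. By Lemma \ref{free}, its maps to $\hX$ given by the two end coefficients are smooth there. So $M$ is smooth at these points, and generic smoothness gives the second assertion.
\end{proof}

\section{The Singularities of Spaces of Chains}

We use the terminology of \cite{KM} for pairs. An lc center is the center of a divisor of log discrepancy $0$, where the pair is required to be lc at the generic point of the center. Let $B$ be an affine space. For a polynomial $g$ on $\A^k\times B$, we write $\deg g$ for its degree in the coordinates of $\A^k$. We extend this linearly to $\mathbb Q$-divisors.

\begin{lemm}\label{center}
Let $\Delta$ be an effective $\mathbb Q$-divisor on $\A^k\times B$, and let $C$ be an lc center of $\Delta$. Then every fiber of $C\rightarrow B$ has dimension at least $k-\deg\Delta$ at each of its points.
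\end{lemm}

\begin{proof}
By semicontinuity it is enough to treat a general nonempty fiber. Let $\gamma$ be its codimension in $\A^k$, and suppose that $\gamma>\deg\Delta$. Let $g$ be a general linear combination of generators of the ideal of $C$, and put
\[\Delta'=(1-\eta)\Delta+\eta'\dv(g),\qquad0<\eta\ll\eta'\ll1.\]
Then $\deg\Delta'<\gamma$, and $\Delta'$ is not klt along $C$. By Bertini's theorem, $\Delta'$ is klt at every point outside $C$ at which $\Delta$ is lc. So $C$ is an irreducible component of the non-klt locus of $\Delta'$.

Restrict to $\Lambda\times B$, where $\Lambda\subseteq\A^k$ is a general affine subspace of dimension $\gamma$. The non-klt locus commutes with this restriction, again by Bertini's theorem. So it now contains a point which is isolated in its fiber over $B$.

Let $\Delta''$ be the closure of the restricted divisor in $\PP^\gamma\times B$, plus the hyperplane at infinity. Then $-(K+\Delta'')$ is ample over $B$. By the Koll\'ar--Shokurov connectedness theorem \cite[Theorem 7.4]{Ko2}, the non-klt locus of $\Delta''$ has connected fibers over $B$. But one fiber contains both the hyperplane at infinity and an isolated point outside it. This is a contradiction.
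\end{proof}

In the next two lemmas, $Y\subseteq\A^k\times B$ is a scheme of pure codimension $r$ defined by $g_1,\ldots,g_r$, and $\Delta=\sum\dv(g_i)$.

\begin{lemm}\label{adjunction}
If $Y$ has rational singularities at $\xi\in Y$, then $\Delta$ is lc at $\xi$, and every lc center of $\Delta$ through $\xi$ contains $Y$ near $\xi$.
\end{lemm}

\begin{proof}
We work near $\xi$. Let $g$ be a function which is not identically zero on $Y$. As $Y$ is canonical, $(Y,\eta\dv(g))$ is lc for small $\eta>0$. The schemes $g_1=\cdots=g_i=0$ are normal, since normality lifts from a Cartier divisor. We apply inversion of adjunction for log canonicity \cite{Kw} $r$ times, and find that $\Delta+\eta\dv(g)$ is lc. So $\Delta$ is lc, and $g$ does not vanish identically on any of its lc centers.
\end{proof}

\begin{lemm}\label{large}
Every fiber of $\Nrat(Y)\rightarrow B$ has dimension at least $k-\sum\deg g_i$ at each of its points.
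\end{lemm}

\begin{proof}
Let $\xi\in\Nrat(Y)$. We claim that for some $\kappa\leq1$ there is an lc center $C$ of $\kappa\Delta$ with $\xi\in C\cap Y\subseteq\Nrat(Y)$.

If $\Delta$ is not lc at $\xi$, let $\kappa<1$ be its log canonical threshold at $\xi$, and let $C$ be an lc center of $\kappa\Delta$ through $\xi$. Then $\Delta$ is lc at no point of $C$, and Lemma \ref{adjunction} gives the claim.

Now suppose that $\Delta$ is lc at $\xi$. Let $\mathfrak m$ be the maximal ideal of the ambient local ring at the generic point of a component of $Y$ through $\xi$. The $g_i$ generate $\mathfrak m$. Otherwise, take the least $i$ with $g_i\in(g_1,\ldots,g_{i-1})+\mathfrak m^2$, and complete $g_1,\ldots,g_{i-1}$ to a regular system of parameters. Give these $i-1$ parameters weight $2$ and the others weight $1$. The resulting valuation has log discrepancy $r+i-1$ and takes a value at least $r+i$ on $\Delta$, which is impossible.

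Hence the Cohen--Macaulay scheme $Y$ is reduced near $\xi$, and its components are lc centers. Let $C$ be the minimal lc center through $\xi$. It is contained in all the others, and it has rational singularities at $\xi$ (\cite[Proposition 1.5]{Ka}, \cite[Theorem 7.2]{FG}). Since $\xi\in\Nrat(Y)$, we must have $\dim C<\dim Y$. Lemma \ref{adjunction} now gives $C\subseteq\Nrat(Y)$. This proves the claim.

Let $I$ be the set of $i$ such that $g_i$ vanishes on $C$. Then $C$ is an lc center of $\kappa\sum_{i\in I}\dv(g_i)$. By Lemma \ref{center}, its fiber has dimension at least $k-\sum_{i\in I}\deg g_i$ at $\xi$. Imposing one of the remaining equations lowers this dimension by at most one. It does not lower it if $\deg g_i=0$, because $g_i$ then vanishes on the whole fiber.
\end{proof}

\begin{prop}\label{ratall}
If $n+1\geq\sum d_j^2+s-c$, then $Y_e$ has rational singularities for every $e\geq0$.
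\end{prop}

\begin{proof}
We use induction on $e$. The set $\Nrat(\hX)$ is contained in the vertex. It is empty by Lemma \ref{large}, since $n+1>s$.

Let $e\geq1$, and suppose that $\Sigma$ is an irreducible component of $\Nrat(Y_e)$. Scaling any $x_k$ is an automorphism of $Y_e$. So is the substitution $x_0\mapsto x_0+\tau x_1$, which slides the end of the chain along its first line. These connected groups preserve $\Sigma$. Hence the closure $Z$ of the image of $\Sigma$ under $(x_0,x_1)$ is a bicone which is stable under $(x,y)\mapsto(x+\tau y,y)$.

The degrees of the equations of $Y_e$ in $x_0$ add up to $\sum d_j(d_j+1)/2$. Their degrees in $x_1$ add up to at most $\sum d_j^2$. By Proposition \ref{chains} we may apply Lemma \ref{large} at a general point of $\Sigma$, once with $x_0$ and once with $x_1$ as the fiber variable. We obtain
\begin{equation}\label{ab}
a(Z)\geq n+1-\sum_j\frac{d_j(d_j+1)}2>s-c,\qquad b(Z)\geq n+1-\sum_jd_j^2\geq s-c.
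\end{equation}
In particular $a(Z)\geq2$ and $b(Z)\geq1$, so a general point of $Z$ spans a line.

If this line is free, then by Lemma \ref{lines} the map $Y_e\rightarrow Y_{e-1}$ which forgets $x_0$ is smooth at a general point of $\Sigma$. This contradicts the induction hypothesis. If the line is not free, then Lemma \ref{key}(2) gives $b(Z)<s-c$ or $a(Z)=b(Z)=s-c$. Both contradict (\ref{ab}).
\end{proof}

\begin{prop}\label{ratgen}
Fix $e$. If $n\geq\sum d_j^2$ and $F_1,\ldots,F_c$ are general, then $Y_e$ has rational singularities.
\end{prop}

\begin{proof}
By the remark after Lemma \ref{elkik}, it suffices to find one choice of forms for which $Y_e$ has codimension $es+c$ and rational singularities. These forms need not define a smooth variety.

For each pair $(j,r)$ with $0<r<d_j$, reserve $d_j$ coordinates $z^{j,r}_1,\ldots,z^{j,r}_{d_j}$ of $V$. Call the remaining coordinates $w$. There are at least $s+1$ of them. Put
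\[F_j=E_j(w)+\sum_{0<r<d_j}z^{j,r}_1\cdots z^{j,r}_{d_j},\]
where the $E_j$ are general forms of degree $d_j$. The cone $\hX'=\{E_1=\cdots=E_c=0\}$ is irreducible, and it has rational singularities by Lemma \ref{large}. For $0<r<d_j$, the function $E_j^{(r)}$ is nonzero on $\hX'\times\hX'$. Indeed, up to a change of coordinates the $E_j$ are general among the forms vanishing at two given points, and the middle coefficients of their restrictions to the joining line are then general.

We now degenerate $Y_e$. Put $\epsilon_i=1/r$ for $i\leq r$ and $\epsilon_i=-1/(d_j-r)$ for $i>r$, and give $z_i^{j,r}(x_k)$ the weight $k\epsilon_i-1/d_j$. The coordinates $w$ get weight $0$. The monomial $\prod_{i\in I}z_i^{j,r}(x_k)\prod_{i\notin I}z_i^{j,r}(x_{k-1})$ has weight $\sum_{i\in I}\epsilon_i-1$. This is negative, except that it is zero for $I=\{1,\ldots,r\}$. So a one-parameter subgroup degenerates the equations of $Y_e$ to the equations $E_j(w_k)=0$ and
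\[E_j^{(r)}(w_{k-1},w_k)+\prod_{i\leq r}z_i^{j,r}(x_k)\prod_{i>r}z_i^{j,r}(x_{k-1})=0,\]
where $w_k=w(x_k)$. No $z$-variable occurs in two of them. The limit scheme is therefore obtained from the product of $(\hX')^{e+1}$ and an affine space by repeating one step: a variety $S$ is replaced by
\[S'=\{z_1\cdots z_d=g\}\subseteq S\times\A^d,\qquad0\neq g\in\OO(S).\]
In particular, the limit has codimension $es+c$.

This step preserves irreducibility and rational singularities. To see it, take a resolution $\widetilde S\rightarrow S$ on which $g$ is locally a monomial. Then $S'\times_S\widetilde S$ is a hypersurface which is smooth in codimension one and is locally analytically binomial. So it has normal toric, hence rational, singularities. Since $S'\rightarrow S$ is flat, the derived direct image of its structure sheaf is $\OO_{S'}$, and $S'$ has rational singularities. Thus the limit has rational singularities, and so does $Y_e$ by Lemma \ref{elkik}.
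\end{proof}

\section{The Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{equations}, Lemma \ref{connected} and Proposition \ref{flat}, the zero locus $\Q_e$ is a nonempty complete intersection of the stated type and dimension. It is connected if this dimension is positive.

By flatness, every component of $\hQ_e$ meets the locus where all $u_k\neq0$. Since $\iota\geq2$, Proposition \ref{basepoints} shows that $\varphi(\F_e^\circ)$ is a smooth dense open substack of $\Q_e$. As $\Q_e$ is Cohen--Macaulay, it is reduced. So it is the closure of $\varphi(\F_e^\circ)$.

For fixed $j$, the coefficients of $H_k$ in (\ref{type}) add up to $1+\cdots+d_j+\cdots+1=d_j^2$. Thus (1) follows from adjunction and Lemma \ref{toric}.

Next we bound the singular locus of $\hQ_e\cap U$. By flatness, it is contained in the singular locus of the fibers over $\A^{e-1}$. Recall that $\Gamma$ is transitive on each coordinate stratum. By Proposition \ref{basepoints}, the singular locus has codimension at least $\iota-1$ over the open stratum, and codimension at least $\iota$ over the strata of codimension one. The preimages of the other strata have codimension at least two. If $\iota\geq3$, Serre's criterion gives normality. This proves (2).

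Finally let $e=2$. The line $\Span(p,q)$ is not contained in $X$. So a point of $\F_2$ is a smooth conic, or a union of a line through $p$ and a line through $q$. Its components are free, so it is unobstructed, and $\F_2$ is a smooth scheme by generic smoothness. For $(x,u)\in\hQ_2\cap U$ we have $x\notin\Span(p,q)$, since otherwise that line would lie on $X$. In particular $\Gamma$ acts freely on $\hQ_2\cap U$. The conics
\[\{[\alpha p+\beta x+\gamma q]:\alpha\gamma=u\beta^2\}\]
lie on $X$ and define a morphism $\Q_2\rightarrow\F_2$. It is bijective, because $[x]$ is recovered as the intersection of the tangent lines at $p$ and $q$. By Zariski's main theorem it is an isomorphism.

The equations $G_{j,\nu}$ have degrees $\min(\nu,2d_j-\nu)$, which is the list (\ref{pantype}). Three of them are
\[dF_1(p)(x),\qquad dF_1(q)(x),\qquad u\,dF_1(p)(q)+F_1^{(2)}(p,x).\]
Since $X$ lies in no hyperplane, $dF_1(p)(q)$ and $dF_1(q)(p)$ are nonzero. So the first two equations define a complement of $\Span(p,q)$ in $V$, and the third expresses $u$ as a quadratic form in $x$. Together they cut out a copy of $\PP^n/\Span(p,q)$ in $T_2$, in which a conic is sent to its plane. The remaining equations define $\F_2$ in this projective space. This proves (3).
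\end{proof}

\begin{proof}[Proof of Theorem \ref{fano}]
Either hypothesis gives $n\geq\sum d_j^2$. So the conditions hold, $\iota\geq3$ and $\dim\Q_e>0$. By Theorem \ref{main} and Lemma \ref{toric}, $\Q_e$ is irreducible and Gorenstein, and $-K_{\Q_e}$ is ample.

By Proposition \ref{ratall} or Proposition \ref{ratgen}, $Y_e$ has rational singularities. By Proposition \ref{flat} and Lemma \ref{elkik}, so does $\cA_e$ near the origin. Since $\cA_e$ is a cone for a positive grading, this holds everywhere. Now $\hQ_e$ is a general fiber of $\cA_e\rightarrow\hX\times\hX$, and $A_e$ is isomorphic to a general fiber of $\cA_e\rightarrow\A^{e-1}$. So both have rational Gorenstein, hence canonical, singularities. An open subset of $A_e$ is a $\Gm$-torsor over $\Mor_e(\PP^1,X)$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mpoints}]
We may assume that $t_1,\ldots,t_m\in\C$. Let $L$ be the space of polynomials $f\in V[t]$ of degree at most $e$ such that $f(t_k)=\lambda_kp_k$ for some scalars $\lambda_k$. It has dimension $(n+1)(e+1-m)+m$. Write $f=\lambda_kp_k+(t-t_k)y_k(t)$. Then
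\[F_j(f)=\sum_{r\geq1}\lambda_k^{d_j-r}(t-t_k)^rF_j^{(r)}(p_k,y_k(t)).\]
For $0<r<d_j$, the coefficient of $(t-t_k)^r$ in $F_j(f)$ is therefore $\lambda_k^{d_j-r}g_{j,k,r}$, where $g_{j,k,r}$ is a form of degree $r$ on $L$ and
\begin{equation}\label{contact}
g_{j,k,r}\equiv F_j^{(r)}(p_k,f'(t_k))\pmod{\lambda_k}.
\end{equation}
The quotient of $F_j(f)$ on division by $\prod_k(t-t_k)^{d_j}$ has $d_j(e-m)+1$ coefficients, each a form of degree $d_j$ on $L$. Let $W\subseteq\PP(L)$ be defined by these coefficients and the $g_{j,k,r}$.

Counting equations shows that $W$ is nonempty and that its components have dimension at least $e\iota-(m-1)N$. Every point of $W$ satisfies $F_j(f)=0$ for all $j$. Where $f$ has no base point on $\PP^1$, the $\lambda_k$ are invertible, and $W$ is the scheme of morphisms in the theorem. By Lemma \ref{free} and generic smoothness, this open set is empty or smooth of dimension $e\iota-(m-1)N$. It remains to show that its complement has smaller dimension.

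Let the $p_k$ vary in $X^\circ$. Write $f=gh$, where $g$ is a binary form of degree $r>0$ and $h\in\Mor_{e-r}(\PP^1,X)$. The map $h$ depends on at most $N+(e-r)\iota$ parameters, by Proposition \ref{flat}. Suppose that $g$ has a simple zero at $\beta$ of the points $t_k$ and a multiple zero at $\gamma$ of them. Then $g$ depends on at most $r'=r-\beta-2\gamma$ parameters, up to a scalar.

If $g(t_k)\neq0$, then $p_k=h(t_k)$ is determined. If $t_k$ is a simple zero, then (\ref{contact}) gives $(p_k,h(t_k))\in Y_1$. Lines through $p_k$ are free, so by Lemma \ref{lines} the point $p_k$ depends on at most $\iota-1$ parameters. At a multiple zero it depends on at most $N$. The total is at most
\[N+(e-r)\iota+r'+\beta(\iota-1)+\gamma N=N+e\iota-r'(\iota-1)-\beta-\gamma(2\iota-N),\]
which is less than $N+e\iota$. So for general $p_1,\ldots,p_m$ the complement has dimension less than $e\iota-(m-1)N$. Hence $W$ is a complete intersection with a smooth dense open subset, and it is reduced.
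\end{proof}

We finish with the examples which show that the bounds are needed. In (1), $\Q_e$ denotes the zero locus defined in Section 3.

\begin{prop}\label{sharp}
\begin{enumerate}
\item Fix $n$ and $d_1,\ldots,d_c$ with $1\leq\iota\leq N/2$. There is a smooth $X$ of this type such that $\dim\Q_e>e\iota-N-1$ for all $p,q$ and all large $e$.
\item Under the conditions, if $n<\sum d_j^2$ and $e\geq5$, then $-K_{\Q_e}$ is not ample.
\item Under the conditions, if $(e-2)(\sum d_j^2-n-1)>\iota$, then $\Q_e$ does not have rational singularities.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $X$ be general among the complete intersections containing a fixed $\Lambda\cong\PP^\iota$. It is smooth outside $\Lambda$ by Bertini's theorem. Along $\Lambda$, the general $c\times(n-\iota)$ matrix of normal derivatives drops rank in codimension $N-\iota+1>\iota$, hence nowhere. So $X$ is smooth.

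Fix $p'\in\Lambda$ and put $l=N+1$. Impose $u_l=u_{e-l}=0$ and $x_l=x_{e-l}=p'$. By Lemma \ref{equations} and Lemma \ref{connected}, we can choose the coordinates with $k<l$ and $k>e-l$ so as to join $p$ to $p'$ and $p'$ to $q$. For $l<k<e-l$, take $u_k=1$ and any $x_k$ in the cone over $\Lambda$. This family maps to $\Q_e$ with finite fibers. Its dimension is $(\iota+1)(e-2l-1)$, which exceeds $e\iota$ for large $e$.

(2) Since $\iota\geq2$, there is a line $\ell\subseteq X$ through $p$. Take $u_1=u_2=u_3=0$ and $x_1=x_3=p$, and let the coordinates with $k\geq4$ represent a fixed point of $\Q_{e-3}$. Letting $x_2$ move along $\ell$ gives a curve in $\Q_e$ on which $H_2$ has degree one and the other $H_k$ have degree zero. Its anticanonical degree is $n+1-\sum d_j^2\leq0$.

(3) Put $k=e-2$. By Theorem \ref{main} for conics, $A_e(p,q)$ contains a point $\xi=(1-t)^kh$ with $h\in A_2$. The scheme $A_e(p,q)\subseteq V^{e-1}$ is the complete intersection defined by the Taylor coefficients at $t=1$ of the polynomials $F_j(f)/t$. The Taylor coefficients $y_0,\ldots,y_{k-1}\in V$ of $f$ at $t=1$ are part of an affine coordinate system, and they vanish at $\xi$.

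Give $y_i$ the weight $k-i$. The resulting monomial valuation has log discrepancy $(n+1)k(k+1)/2$. Its value on the $\nu$-th Taylor coefficient of $F_j(f)/t$ is at least $d_jk-\nu$. Since
\[(n+1)\frac{k(k+1)}2-\sum_j\frac{d_jk(d_jk+1)}2=\frac k2\Bigl(\iota-k\bigl(\textstyle\sum_jd_j^2-n-1\bigr)\Bigr)<0,\]
the sum of the divisors of these equations is not lc at $\xi$. Lemma \ref{adjunction} completes the proof.
\end{proof}

\end{document}
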